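\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ordo}{\mathrm O}
\newcommand{\Pol}{\mathrm{Pol}_{m,n,q}}
\newcommand{\Bop}{\mathbf B}
\newcommand{\Tope}{\mathbf T}
\newcommand{\Aop}{\mathbf A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Boundary universality for polyanalytic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haimi and Hedenmalm found the boundary scaling limit of the $q$-analytic polynomial kernels for the potential $Q=|z|^2$. We prove that this limit is universal. It appears, for every $q$, at every regular boundary point of the droplet near which $Q$ is $C^2$ with $\Delta Q>0$, whatever the shape of the rest of the droplet. If $Q$ is real-analytic near the point, the error is $\Ordo(m^{-1/2+\varepsilon})$, as in the Gaussian case.

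If $Q$ is $C^3$ with $\Delta Q>0$ near an arbitrary point of the droplet, regular or singular, we determine all limits at scale $m^{-1/2}$ about centers tending to that point. The blown-up droplet is the empty set, the plane, a half-plane, a strip or a parabolic region, and it determines the limiting kernel explicitly. All five cases occur.

Finally, for droplets with connected bulk, the Berezin measure at an exterior point tends to harmonic measure, with no assumption of boundary regularity.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Notation.}
We put $\mathrm dA=\pi^{-1}\mathrm dx\,\mathrm dy$ and $\Delta=\partial\bar\partial$. The disk with center $a$ and radius $r$ is $\D(a,r)$, and $H_r$ is the monic Hermite polynomial for the weight $\e^{-t^2/2}$. The microscopic variable is $\xi=x+\ii y$. A function is {\em $q$-analytic} if it equals $\sum_{r<q}\bar\xi^rF_r(\xi)$ with holomorphic {\em components} $F_r$. The constants $C,N$ may change from line to line.
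\medskip

\noindent{\bf The ensembles.}
Let $Q:\C\to(-\infty,+\infty]$ be continuous, not identically $+\infty$, and such that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Fix $q\ge1$. Throughout, $m\to+\infty$ along a sequence, and $n=m+\Ordo(1)$. The space
\[
\Pol=\operatorname{span}\{z^j\bar z^r:\ 0\le j<n,\ 0\le r<q\}\subset L^2(\e^{-mQ}\mathrm dA)
\]
has a reproducing kernel $K_{m,n,q}$, which generates a determinantal process of $nq$ points. For $q=1$ this is the random normal matrix model. The Berezin measure rooted at $z$ is the probability measure
\[
\mathrm dB_m^{\langle z\rangle}(w)=\frac{|K_{m,n,q}(w,z)|^2}{K_{m,n,q}(z,z)}\,\e^{-mQ(w)}\dd A(w).
\]

\noindent{\bf The droplet.}
Let $\widehat Q$ be the largest subharmonic minorant of $Q$ which is $\log|z|^2+\Ordo(1)$ at infinity. It is continuous. The {\em droplet} $S$ is the support of the equilibrium measure $\Delta\widehat Q$. It is compact, it has no isolated points, and $u:=Q-\widehat Q\ge0$ vanishes on it; see \cite{ST}. Our only further global assumption is that {\em $Q$ is H\"older continuous in a neighborhood of $S$}.
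\medskip

\noindent{\bf Local blow-ups.}
Fix $z_0\in S$ such that {\em $Q$ is $C^2$ near $z_0$ and $\Delta Q(z_0)>0$}. Let $z_m\to z_0$ be arbitrary centers, and put
\begin{gather*}
\rho=(m\Delta Q(z_0))^{-1/2},\qquad S_m=\rho^{-1}(S-z_m),\qquad u_m(\xi)=mu(z_m+\rho\xi),\\
h_m(\xi)=m\big[\tfrac12Q(z_m)+\partial Q(z_m)\rho\xi+\tfrac12\partial^2Q(z_m)\rho^2\xi^2\big],\\
\varphi_m(\xi)=mQ(z_m+\rho\xi)-2\re h_m(\xi),\qquad \psi_m(\xi)=m\widehat Q(z_m+\rho\xi)-2\re h_m(\xi).
\end{gather*}
Then $\varphi_m=\psi_m+u_m\to|\xi|^2$ in $C^2_{\rm loc}$, and $\psi_m$ is subharmonic. The map $p\mapsto\rho\,p(z_m+\rho\xi)\e^{-h_m(\xi)}$ is an isometry of $\Pol$ onto a subspace $\mathcal P_m$ of $L^2(\e^{-\varphi_m}\mathrm dA)$, whose kernel is
\[
\hat K_m(\xi,\eta)=\rho^2K_{m,n,q}(z_m+\rho\xi,z_m+\rho\eta)\,\e^{-h_m(\xi)-\overline{h_m(\eta)}}.
\]
Locally uniform convergence of $\hat K_m$ implies convergence of all intensities of the blow-up process. The blow-up Berezin density is
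\[
\hat B_m(\xi)=|\hat K_m(\xi,0)|^2\e^{-\varphi_m(\xi)}/\hat K_m(0,0).
\]
We write $S_m\to\Sigma$ if $1_{S_m}\to1_\Sigma$ in $L^1_{\rm loc}$. We call $z_0$ a {\em regular boundary point} if $r^{-1}(S-z_0)$ tends in this sense to a half-plane as $r\to0$. After a rotation, the half-plane is $\{x\le0\}$.
\medskip

\noindent{\bf Earlier work.}
For $Q=|z|^2$ and $z_m=1$, Haimi and Hedenmalm \cite[Proposition 5.9, Theorem 5.10]{HH} showed that
\begin{equation}\label{edge}
\hat K_m(\xi,\eta)\longrightarrow\sum_{r=0}^{q-1}\frac{\e^{\xi\bar\eta}}{r!\sqrt{2\pi}}
\int_{-\infty}^{-\xi-\bar\eta}H_r(t+\xi-\eta)H_r(t+\bar\eta-\bar\xi)\,\e^{-t^2/2}\dd t,
\end{equation}
with error $\Ordo(m^{-1/2+\varepsilon})$. They also treated interior and exterior points, and asked about general $Q$. Haimi \cite{Hai} proved bulk universality for locally real-analytic $Q$, with details for $q=2$. We know of no boundary universality theorem for $q\ge2$.

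For $q=1$, Hedenmalm and Wennman \cite{HW} proved \eqref{edge} for real-analytic $Q$ when $\partial S$ is a smooth Jordan curve. Cronvall and Wennman \cite{CW} allowed finitely many analytic curves. Both theorems exclude singular points anywhere on $\partial S$. Near cusps and double points, Ameur, Kang, Makarov and Wennman \cite{AKMW} obtained nontrivial subsequential limits about moving centers. The natural candidates for these limits are the strip kernels of \cite{FKS,AKM}. See \cite{KLY} for an explicit model with a merging singularity, and \cite{Am} for the related bulk problem in almost Hermitian ensembles. Exterior Berezin measures for $q=1$ are studied in \cite{AHM1,AHM2}.
\medskip

\noindent{\bf Results.}
By a {\em model set} we mean the plane, or a closed half-plane, strip, or convex region bounded by a parabola. To each model set $\Sigma$ we attach an explicit kernel $K_{\Sigma,q}$; see \eqref{slab} and \eqref{airy}. The main result, Theorem \ref{main}, says that
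\[
S_m\to\Sigma\quad\Longrightarrow\quad \hat K_m\to K_{\Sigma,q}.
\]
In particular, \eqref{edge} holds at every regular boundary point, for every $q$, under the hypotheses above.

If $Q$ is $C^3$ near $z_0$, the list is complete: every sequence of centers has a subsequence along which either $S_m$ tends to a model set, or $S_m\to\emptyset$ and $\hat K_m\to0$. This identifies the limits at cusps and double points. By Proposition \ref{example}, the list cannot be shortened. To our knowledge, both the $C^2$ theorem and the classification are new even for $q=1$.

Theorem \ref{rate} recovers the error term of \cite{HH} when $Q$ is real-analytic near a regular point. Theorem \ref{exterior} extends the harmonic measure theorem of \cite{HH} to droplets with connected bulk.
\medskip

\noindent{\bf Methods.}
Normal families and the maximum principle are used as in \cite{AKM}. The idea of locating the limiting kernel by a Paley--Wiener theorem is taken from \cite{CW}, and H\"ormander's estimate with weights built from $\widehat Q$ is familiar from \cite{AHM1}. What we add is that both the maximum principle and the $\bar\partial$-estimate can be run with a loss which is polynomial in $\xi$ and uniform in $m$, and that the limiting spaces are insensitive to such a loss. This replaces the global constructions of \cite{HW,CW}, and it also absorbs the factors $\bar\xi^r$.
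\medskip

\noindent{\bf Open problems.}
We do not treat points with $\Delta Q(z_0)=0$, growing $q$, or exterior points of disconnected droplets.

\section{Polyanalytic Bargmann--Fock spaces of model sets}

\noindent{\bf The poly-Bargmann transforms.}
Let $A^2_q$ be the space of $q$-analytic functions in $L^2(\e^{-|\xi|^2}\mathrm dA)$. We recall some facts from \cite{Vas} and \cite[Sections 2 and 4]{HH}. The kernel of $A_q^2$ is $L^1_{q-1}(|\xi-\eta|^2)\e^{\xi\bar\eta}$, where $L^1_{q-1}$ is a Laguerre polynomial. The operators $\Tope_r=(r!)^{-1/2}(\partial-\bar\xi)^r$ are isometric on $A^2_1$, and $A^2_q=\bigoplus_{r<q}\Tope_rA^2_1$. The Bargmann transform $\Bop:L^2(\R)\to A^2_1$ is unitary, and
\begin{equation}\label{barg}
\Tope_r\Bop f(\xi)=\e^{-\xi^2/2}\int_\R f(t)b_r(\xi,t)\dd t,\qquad
b_r(\xi,t)=\frac{H_r(t-2x)\,\e^{t\xi-t^2/4}}{(2\pi)^{1/4}\sqrt{r!}}.
\end{equation}

\noindent{\bf The obstacle function of a model set.}
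For a model set $\Sigma$, let $U=U_\Sigma$ be the $C^1$ function which vanishes on $\Sigma$ and has $\Delta U=1_{\C\setminus\Sigma}$. It is unique, since the difference of two such functions is harmonic and vanishes on an open set. Up to rigid motions there are two cases.

{\em Slabs.} Here $\Sigma=\{2x\in I\}$, where $I\subset\R$ is a closed nondegenerate interval, possibly unbounded. Then $U=\frac12\operatorname{dist}(2x,I)^2$. We let $\Aop$ be the identity on $L^2(\R)$.

{\em Parabolas.} Here $\Sigma=\{2x+\kappa y^2\le0\}$ with $\kappa>0$. We put $I=(-\infty,0]$, and let $\Aop$ multiply $\hat f(k)=\int f(t)\e^{-\ii kt}\dd t$ by $\e^{\ii\kappa k^3/3}$. Write $k=k_1+\ii k_2$ and
\[
\Psi(\xi,k)=2\ii k\xi-k^2+\tfrac13\ii\kappa k^3,\qquad \xi(k)=-\ii k-\tfrac12\kappa k^2.
\]
Then $\partial_k\Psi=0$ at $\xi=\xi(k)$. Since $1+2\kappa\xi(k)=(1-\ii\kappa k)^2$, the map $k\mapsto\xi(k)$ takes the upper half-plane conformally onto $\C\setminus\Sigma$. At $\xi=\xi(k)$,
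\begin{equation}\label{Upar}
U(\xi)=2y^2-2\re\Psi(\xi,k)=2k_2^2\big(1+\kappa^2k_1^2+\tfrac23\kappa k_2\big).
\end{equation}
Indeed, the second equality is a direct calculation, the middle expression has Laplacian $1$, and the last one vanishes to second order on $\partial\Sigma$. Differentiation gives $\partial_xU=4k_2$ at $\xi(k)$, that is,
\begin{equation}\label{Ux}
\partial_xU(\xi)=4\kappa^{-1}\big(\re\sqrt{1+2\kappa\xi}-1\big)_+ .
\end{equation}
This is nondecreasing in $x$, and at least $4\kappa^{-1}(\sqrt{1+2\kappa x}-1)$ for $x\ge0$.

In both cases $U\ge0$ and $|\nabla U|\le C(1+|\xi|)$.
\medskip

\noindent{\bf A Paley--Wiener theorem.}
Put $V=|\xi|^2-U$. An entire function $F$ is {\em tempered} if $|F|^2\e^{-V}=\Ordo(|\xi|^N)$ at infinity for some $N$, and {\em rapid} if this holds for all $N<0$. A $q$-analytic function is tempered or rapid if its components are. We define
\[
\mathcal H_{\Sigma,q}=\{F\in A^2_q:\ F\text{ is tempered}\}.
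\]
These notions are covariant under rotations and under the unitary translations $F\mapsto\e^{-\xi\bar a-|a|^2/2}F(\xi+a)$. So it suffices to study the two normal forms.

We use the following form of the Paley--Wiener--Schwartz theorem \cite[Theorem IX.16]{RS}. If a holomorphic function in $\{k_2>0\}$ is bounded by $C(1+|k|+k_2^{-1})^N$, then its distributional boundary value is the Fourier transform of a distribution supported in $(-\infty,0]$.

\begin{prop}\label{PW}
We have $\mathcal H_{\Sigma,1}=\Bop\Aop L^2(I)$, and the rapid functions are dense in this space.
\end{prop}

\begin{proof}
Let $F=\Bop\Aop f$ with $f\in L^2(\R)$. We shall prove:
\begin{enumerate}
\item[(i)] if $f$ is supported in $I$, then $|F|^2\e^{-V}$ is bounded;
\item[(ii)] if $F$ is tempered, then $f$ is supported in $I$.
\end{enumerate}
This also gives the density. Indeed, $\xi\Bop g=\Bop[\frac12tg-g']$, and for parabolas $\Aop^{-1}t\Aop=t+\kappa\partial_t^2$. Hence $\Bop\Aop C_c^\infty(\operatorname{int}I)$ is invariant under multiplication by $\xi$, and by (i) it consists of rapid functions.

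{\em Slabs.} Put $\Gamma(\xi)=\e^{\xi^2/2}F(\xi)=(2\pi)^{-1/4}\int f(t)\e^{t\xi-t^2/4}\dd t$. Then
\[
|F|^2\e^{-V}=|\Gamma|^2\e^{-2M(x)},\qquad M(x)=\max_{t\in I}\,(tx-t^2/4).
\]
The Cauchy--Schwarz inequality gives (i). If $\beta=\sup I$ is finite, then $M(x)\le\beta x$ for $x\ge0$. For tempered $F$, the function $\e^{-\beta\xi}\Gamma$ is therefore polynomially bounded in the right half-plane, so $f=0$ on $(\beta,\infty)$. The other endpoint is treated in the same way.

{\em Parabolas.} By Fourier inversion, with an absolute constant $c_0$,
\[
\Phi(\xi):=\e^{-\xi^2/2}F(\xi)=c_0\int_\R\hat f(k)\e^{\Psi(\xi,k)}\dd k,\qquad |F|^2\e^{-V}=|\Phi|^2\e^{U-2y^2}.
\]
On $\Sigma$, (i) is the usual pointwise bound in $A^2_1$. For $\xi=\xi(k)\notin\Sigma$, we move the contour to $k+\R$, using that $\hat f$ is in the Hardy space of the upper half-plane. For real $t$, \eqref{Upar} gives
\[
\re\Psi(\xi,k+t)=y^2-\tfrac12U(\xi)-(1+\kappa k_2)t^2,
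\]
and (i) follows from the Cauchy--Schwarz inequality.

For (ii), suppose that $|\Phi|\le C(1+|\xi|)^N\e^{y^2-U/2}$. In each horizontal strip, $\Phi$ is then polynomially bounded, and by \eqref{Ux} it decays superexponentially as $x\to+\infty$. Thus
\[
J(k)=\int_\R\Phi(\xi)\e^{-\Psi(\xi,k)}\dd\xi
\]
is holomorphic for $k_2>0$. Since $\Phi|_\R\in L^2$, Plancherel's theorem shows that $J(\cdot+\ii k_2)$ tends in $L^2_{\rm loc}$ to a nonzero constant multiple of $\hat f$ as $k_2\to0$.

Move the contour to the horizontal line through $\xi(k)$. There the integrand is at most $C(1+|\xi|)^N\e^{-E(x)}$, where
\[
E=\tfrac12U-y^2+\re\Psi(\cdot,k),\qquad E'=\tfrac12\partial_xU-2k_2.
\]
By \eqref{Upar} and \eqref{Ux}, $E$ is convex and $E=E'=0$ at $\xi(k)$, so $E\ge0$. Moreover, $E'=-2k_2$ for $x\le-\kappa y^2/2$, and $E'\ge1$ for $x\ge C(1+k_2)^2$. It follows that $|J(k)|\le C(1+|k|+k_2^{-1})^{N'}$ for some $N'$. Hence $f$ is supported in $(-\infty,0]$.
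\end{proof}

\begin{prop}\label{poly}
We have $\mathcal H_{\Sigma,q}=\bigoplus_{r<q}\Tope_r\mathcal H_{\Sigma,1}$. This is a closed subspace of $A^2_q$ in which the rapid functions are dense.
\end{prop}

\begin{proof}
The oscillation of $V$ on $\D(\xi,(1+|\xi|)^{-1})$ is bounded. By Cauchy's estimate, differentiation preserves both the tempered and the rapid entire functions. The components of $\Tope_rG$ are multiples of derivatives of $G$, and the top one is a nonzero multiple of $G$. By descending induction, $\sum_{r<q}\Tope_rG_r$ is tempered, or rapid, exactly when all the $G_r$ are. Now apply Proposition \ref{PW}.
\end{proof}

\noindent{\bf The reproducing kernels.}
Let $K_{\Sigma,q}$ be the kernel of $\mathcal H_{\Sigma,q}$. For slabs, \eqref{barg} gives
\begin{equation}\label{slab}
K_{\Sigma,q}(\xi,\eta)=\sum_{r<q}\frac{\e^{\xi\bar\eta}}{r!\sqrt{2\pi}}\int_I H_r(t-2\re\xi)H_r(t-2\re\eta)\,\e^{-(t-\xi-\bar\eta)^2/2}\dd t.
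\end{equation}
For $I=(-\infty,0]$ this is the kernel in \eqref{edge}. For parabolas, completing the cube in $\Psi$ gives
\begin{gather}\label{airy}
K_{\Sigma,q}(\xi,\eta)=\sum_{r<q}\int_0^\infty \Tope_ra_s(\xi)\,\overline{\Tope_ra_s(\eta)}\dd s,\\
a_s(\xi)=\frac{(8\pi)^{1/4}}{\kappa^{1/3}}\exp\Big(\frac{\xi^2}2+\frac{2\xi+s}{\kappa}+\frac2{3\kappa^2}\Big)
\operatorname{Ai}\Big(\frac{2\xi+s+\kappa^{-1}}{\kappa^{1/3}}\Big).\notag
\end{gather}
For $q=1$ this is, up to normalization, Bender's interpolating Airy kernel \cite{Ben}. In all cases $K_{\Sigma,q}(\xi,\xi)>0$.

\section{Blow-ups of the droplet}

\noindent{\bf Facts about the obstacle problem.}
We use the following known results.
\begin{enumerate}
\item[(O1)] Near $z_0$, the function $u$ is $C^{1,1}$ \cite{Caf}. Hence $\Delta u=1_{\C\setminus S}\Delta Q$ there.
\item[(O2)] If $U\ge0$ solves $\Delta U=1_{\{U>0\}}$ in $\C$, then $U$ is convex. If $\{U=0\}$ has interior points, it is a model set or a filled ellipse. This is Sakai's theorem \cite{Sak}; see also \cite[Theorem 1.1]{EFW}.
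\item[(O3)] If $\Delta Q$ is H\"older continuous near $z_0$, then every limit of $r^{-2}u(z_0+r\xi)$ as $r\to0$ is either a nonnegative quadratic form or of the form $(\re a\xi)_+^2$ \cite{Caf,FGS}.
\item[(O4)] Let $w_\pm$ be continuous on $\D(0,2)$, with $0\le w_\pm\le1$, $w_+w_-=0$ and $4\Delta w_\pm\ge-1$. Then, with an absolute constant,
\[
\int_{\D(0,r)}|\nabla w_+|^2\dd A\int_{\D(0,r)}|\nabla w_-|^2\dd A\le Cr^4,\qquad 0<r\le1.
\]
This is the estimate of Caffarelli, Jerison and Kenig \cite{CJK}, combined with Caccioppoli's inequality.
\end{enumerate}

\begin{lem}\label{cases}
Every subsequence has a further subsequence along which one of the following holds.
\begin{enumerate}
\item[(A)] $|\nabla u_m(0)|\to\infty$, and $S_m\to\emptyset$.
\item[(B)] $u_m-u_m(0)\to U$ in $C^1_{\rm loc}$, where $U$ is a quadratic polynomial with $\Delta U=1$, and $S_m\to\emptyset$.
\item[(C)] $u_m\to U$ in $C^1_{\rm loc}$ and $S_m\to\Sigma=\{U=0\}$. Either $\Sigma$ is a filled ellipse, or it is a model set and $U=U_\Sigma$.
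\end{enumerate}
\end{lem}

\begin{proof}
By (O1), the Hessians of $u_m$ are uniformly bounded on disks which exhaust $\C$. Also, $u_m$ and $\nabla u_m$ vanish on $S_m$ there. So if $|\nabla u_m(0)|$ or $u_m(0)$ tends to infinity, then $S_m$ leaves every compact set. This gives (A) or, when the gradients stay bounded, (B), by Liouville's theorem.

Otherwise we may assume that $u_m\to U\ge0$ in $C^1_{\rm loc}$, where $U$ has bounded Hessian. Then $\Delta U=1$ on $\{U>0\}$, and $\Delta U=0$ almost everywhere on $\Sigma=\{U=0\}$. Since $\Delta u_m\to\Delta U$ weakly, $1_{S_m}\to1_\Sigma$ weakly. As the limit is an indicator function, the convergence holds in $L^1_{\rm loc}$. If the convex set $\Sigma$ has no interior, we are in case (B). If it has, (O2) gives (C).
\end{proof}

\noindent{\bf A monotone direction.}
We now apply (O4) to a directional derivative, a standard device in free boundary theory; see \cite{PSU}.

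\begin{lem}\label{flat}
Let $Q$ be $C^3$ near $z_0$. Then the Hessian of $U$ is singular in case {\rm(B)}, and ellipses do not occur in case {\rm(C)}.
\end{lem}

\begin{proof}
Both claims follow if we find a direction $e$ such that $\partial_eU$ does not change sign. Choose $w_j\in S\setminus\{z_0\}$ with $\delta_j=|w_j-z_0|\to0$. Along a subsequence, $\delta_j^{-2}u(z_0+\delta_j\xi)$ converges in $C^1_{\rm loc}$ to a function with a zero on the unit circle. By (O3), this function is constant in some direction $e$.

Near $z_0$, the function $v=\partial_eu$ is Lipschitz, vanishes on $\{u=0\}$, and satisfies $\Delta v=\partial_e\Delta Q$ on $\{u>0\}$. Hence $4\Delta v_\pm\ge-\Lambda$ for a constant $\Lambda$. Given $\epsilon>0$, choose $\delta=\delta_j$ such that $\Lambda\delta\le\epsilon$ and $|v|\le\epsilon\delta$ on $\D(z_0,3\delta)$. For large $m$, (O4) applies to $v_\pm(z_m+\delta\xi)/(\epsilon\delta)$. We take $r=R\rho/\delta$ and let $m\to\infty$. By weak lower semicontinuity,
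\[
\int_{\D(0,R)}|\nabla(\partial_eU)_+|^2\dd A\int_{\D(0,R)}|\nabla(\partial_eU)_-|^2\dd A\le CR^4\epsilon^4.
\]
As $\epsilon$ is arbitrary, one of $(\partial_eU)_\pm$ is constant on $\D(0,R)$. This holds for each $R$, so $\partial_eU$ does not change sign.
\end{proof}

\noindent{\bf All model sets occur.}
The next construction is in the spirit of Schaeffer's examples \cite{Sch}.

\begin{prop}\label{example}
There is a $C^\infty$ potential with $0\in S$ and $\Delta Q(0)>0$ for which the empty set and, up to rigid motions, every model set is a limit of $S_m$, for suitable $m\to\infty$ and $z_m\to0$.
\end{prop}

\begin{proof}
The disks $D_j=\D(2^{-j}\ii,2^{-j-2})$, $j\ge1$, are disjoint. Let $0\le\chi_j\le1$ be smooth, compactly supported in $D_j$, and equal to $1$ on the concentric disk of half the radius. Let $E_j$ be the concentric filled ellipse with vertical semi-axis $2^{-j-4}$ and small horizontal semi-axis $d_j$. Let $U_j$ be the classical solution of the equation in (O2) with zero set $E_j$.

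By convexity, the Hessian of $U_j$ is bounded independently of $d_j$. Any limit as $d_j\to0$ is a nonnegative quadratic polynomial with Laplacian $1$ which vanishes on a segment of the imaginary axis. Thus $U_j\to2x^2$. The convergence is smooth off that segment, because the difference is harmonic outside $E_j$. Put
\[
u_*=2x^2+\sum_j\chi_j\cdot(U_j-2x^2)\ge0,\qquad E=\{0\}\cup\bigcup_jE_j.
\]
If $d_j\to0$ fast enough, then $\Delta u_*+1_E$ is a $C^\infty$ function which equals $1$ at $0$. Let $g\ge0$ be smooth, zero on $\D(0,1)$, and equal to $|z|^2$ near infinity. Then
\[
Q(z)=\frac1{A(E)}\Big(u_*(z)+\int_E\log|z-w|^2\dd A(w)\Big)+g(z)
\]
is smooth, and Frostman's characterization of the equilibrium measure \cite{ST} shows that $S=E$.

Blowing up at the centers of $E_j$, with $\rho$ proportional to $d_j$, gives all strips. Blowing up at the tips, with $\rho$ proportional to $2^jd_j^2$, gives all parabolas. Much smaller scales give the plane, the half-plane and the empty set.
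\end{proof}

\section{Reproducing kernel and Berezin density asymptotics near the droplet}

\noindent{\bf Growth estimates.}
Interior estimates for the elliptic operator $\bar\partial^q$ show that $q$-analytic functions satisfy
\begin{equation}\label{interior}
|\bar\partial^jp(z)|^2\le Cr^{-2j-2}\int_{\D(z,r)}|p|^2\dd A,
\end{equation}
and similarly for the other derivatives. Multiplication by a holomorphic function commutes with $\bar\partial$. Removing the affine part of $Q$ in this way, we get
\begin{equation}\label{local}
|\bar\partial^jp(z)|^2\e^{-mQ(z)}\le Cm^{j+1}\int_{\D(z,m^{-1/2})}|p|^2\e^{-mQ}\dd A,
\end{equation}
uniformly on compact subsets of any open set where $Q$ is $C^2$. In particular, the kernels $\hat K_m$ and their derivatives are locally uniformly bounded.

\begin{lem}\label{growth}
There is an $N$ with the following property. For each $R$ there is a $C$ such that, for large $m$, the components of any $F\in\mathcal P_m$ with $\|F\|\le1$ satisfy
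\[
|F_r(\xi)|^2\e^{-\psi_m(\xi)}\le C(1+|\xi|^2)^N\exp\Big(\sup_{\D(a,1)}u_m\Big),\qquad \xi\in\C,\ |a|\le R.
\]
\end{lem}

\begin{proof}
By \eqref{local}, $|\bar\partial^jF|^2\e^{-\varphi_m}\le C$ as long as $z_m+\rho\xi$ lies in a fixed neighborhood of $z_0$. On the rest of $S$, we use \eqref{interior} with $r=m^{-1/\alpha}$, where $\alpha$ is the H\"older exponent of $Q$. This bounds the same quantity by a power of $m$, and at those points $m\le C|\xi|^2$. Since
\[
F_r=\sum_{j=r}^{q-1}\frac{(-\bar\xi)^{j-r}}{r!(j-r)!}\,\bar\partial^jF,
\]
we obtain $|F_r|^2\e^{-\varphi_m}\le C(1+|\xi|^2)^N$ on $Y=S_m\cup\overline{\D(a,1)}$. We may assume that $N\ge n-m$. The function
\[
\log|F_r|^2-\psi_m-N\log|\xi-a|^2
\]
is subharmonic off $Y$. It is bounded above near infinity, because $F_r\e^{h_m}$ is a polynomial of degree less than $n$. On $\partial Y$ it is at most $C+\sup_{\D(a,1)}u_m$. The maximum principle completes the proof.
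\end{proof}

\noindent{\bf Approximation by polynomials.}
Let $\chi_R(\xi)=\chi(\xi/R)$, where $0\le\chi\le1$ is smooth, equals $1$ on $\D(0,1)$, and is compactly supported in $\D(0,2)$.

\begin{lem}\label{approx}
Suppose that $u_m\to U_\Sigma$ locally uniformly, for a model set $\Sigma$. Fix $N\ge q+\sup|m-n|$. There is a $C$ such that the following holds for large $m$. If $f$ is smooth with compact support, there is a function $v$ such that $(f-v)\e^{h_m}$ is a holomorphic polynomial of degree less than $n$, and
\[
\int_\C|v|^2(1+|\xi|^2)^N\e^{-\varphi_m}\dd A\le C\int_\C|\bar\partial f|^2(1+|\xi|^2)^{N+2}\e^{-\psi_m}\dd A.
\]
\end{lem}

\begin{proof}
We have $\Delta\psi_m\to1_\Sigma$ weakly, and $\Sigma$ has infinite area. So for large $m$ there are positive measures $\nu_m\le\Delta\psi_m\dd A$ of mass $N+2$, supported in a fixed disk and with uniformly bounded densities. The function
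\[
\tilde\psi_m(\xi)=\psi_m(\xi)-\int\log|\xi-\eta|^2\dd\nu_m(\eta)
\]
is subharmonic. It equals $\psi_m-(N+2)\log(1+|\xi|^2)+\Ordo(1)$, uniformly in $\xi$ and $m$. H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} gives a solution of $\bar\partial v=\bar\partial f$ with
\[
\int|v|^2(1+|\xi|^2)^{-2}\e^{-\tilde\psi_m}\dd A\le\int|\bar\partial f|^2\e^{-\tilde\psi_m}\dd A.
\]
Since $\psi_m\le\varphi_m$, the stated estimate follows. The entire function $P=(f-v)\e^{h_m}$ satisfies $\int|P|^2(1+|\xi|^2)^{N-m}\dd A<\infty$. It is therefore a polynomial of degree less than $m-N-1<n$.
\end{proof}

Let $F$ be a rapid $q$-analytic function. We apply the lemma to each $\chi_RF_r$, and use that $\psi_m\to V$ locally uniformly. This gives functions $v_{m,R}$ with
\begin{equation}\label{recover}
\chi_RF-v_{m,R}\in\mathcal P_m,\qquad \lim_{R\to\infty}\limsup_{m\to\infty}\|v_{m,R}\|_{L^2(\e^{-\varphi_m})}=0.
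\end{equation}

\noindent{\bf The blow-up of the kernel.}
We arrive at the main result. The global assumptions on $Q$ are those of the introduction.

\begin{thm}\label{main}
Let $q\ge1$ and $z_m\to z_0\in S$, where $Q$ is $C^2$ near $z_0$ and $\Delta Q(z_0)>0$.
\begin{enumerate}
\item[(a)] If $S_m\to\Sigma$ for a model set $\Sigma$, then $\hat K_m\to K_{\Sigma,q}$ locally uniformly on $\C^2$, and
\[
\hat B_m(\xi)\longrightarrow\frac{|K_{\Sigma,q}(\xi,0)|^2}{K_{\Sigma,q}(0,0)}\,\e^{-|\xi|^2}\quad\text{in }L^1(\C).
\]
In particular, \eqref{edge} holds when $z_m=z_0$ is a regular boundary point.
\item[(b)] Let $Q$ be $C^3$ near $z_0$. Then every subsequence of $S_m$ has a further subsequence which tends to a model set or to $\emptyset$. If $S_m\to\emptyset$, then $\hat K_m\to0$ locally uniformly.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to identify the limit along a subsequence for which $\hat K_m$ converges in $C^\infty_{\rm loc}$ and one of the cases of Lemma \ref{cases} holds. Fix $\eta$, and let $G=\lim\hat K_m(\cdot,\eta)$. The squared norms $\|\hat K_m(\cdot,\eta)\|^2=\hat K_m(\eta,\eta)$ are bounded, so $G\in A^2_q$ by Fatou's lemma. In cases (B) and (C), Lemma \ref{growth} with $a=0$ gives
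\begin{equation}\label{temp}
|G_r(\xi)|^2\le C(1+|\xi|^2)^N\e^{|\xi|^2-U(\xi)}.
\end{equation}

(a) We are in case (C) with $U=U_\Sigma$, so $G\in\mathcal H_{\Sigma,q}$. Let $F$ be rapid and $R>|\eta|+1$. By \eqref{recover},
\[
F(\eta)-v_{m,R}(\eta)=\int_\C(\chi_RF-v_{m,R})\,\overline{\hat K_m(\cdot,\eta)}\,\e^{-\varphi_m}\dd A.
\]
The function $v_{m,R}$ is $q$-analytic in $\D(\eta,1)$, so $|v_{m,R}(\eta)|\le C\|v_{m,R}\|$. Letting first $m\to\infty$ and then $R\to\infty$, we get $F(\eta)=\langle F,G\rangle_{A^2_q}$. By Proposition \ref{poly}, this extends to all $F\in\mathcal H_{\Sigma,q}$. Hence $G=K_{\Sigma,q}(\cdot,\eta)$. The probability densities $\hat B_m$ now converge pointwise to a probability density, so they converge in $L^1$ by Scheff\'e's lemma.

(b) The first assertion follows from Lemmas \ref{cases} and \ref{flat}. If $S_m\to\emptyset$, we are in case (A) or (B).

In case (A), fix $\xi$ and put $a=\xi-2\nabla u_m(0)/|\nabla u_m(0)|$. The Hessian bound gives
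\[
\sup_{\D(a,1)}u_m-u_m(\xi)\le C-|\nabla u_m(0)|\to-\infty,
\]
so $G(\xi)=0$ by Lemma \ref{growth}.

In case (B), $|\xi|^2-U=2\re g$ for a holomorphic polynomial $g$. By \eqref{temp} and Liouville's theorem, $G=P\e^g$, where $P$ is a polynomial in $\xi,\bar\xi$ with $\int|P|^2\e^{-U}\dd A<\infty$. By Lemma \ref{flat}, $U$ is affine on every line in a certain direction. The integral of $|P|^2\e^{-U}$ over such a line diverges unless $P$ vanishes on it. By Fubini's theorem, $P=0$.
\end{proof}

\section{The error term at an analytic boundary point}

\noindent{\bf Purpose of the section.}
Here $z_m=z_0$ is a regular boundary point near which $Q$ is real-analytic. We fix $0<\varepsilon<\frac12$, put $\delta=m^{-1/2+\varepsilon}$, and show that the error in \eqref{edge} is $\Ordo(\delta)$. A quantity is {\em negligible} if it is $\Ordo(m^{-N})$ for all $N$.
\medskip

\noindent{\bf Straightening the boundary.}
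Near $z_0$, the droplet is one side of a real-analytic arc \cite{Caf,KN}. The restriction of $\widehat Q$ to the other side continues across the arc as $2\re h$, with $h$ holomorphic. Let $\gamma$ be a conformal map near $0$ which takes the imaginary axis to the arc, with $\gamma(0)=z_0$ and $\gamma'(0)=\Delta Q(z_0)^{-1/2}$. In this section we use the coordinate $\xi$ given by $z=\gamma(w)$, $w=m^{-1/2}\xi$. We restrict it to $|\xi|\le2L$, where $L=c\sqrt m$.

The function $Q-2\re h$ vanishes to second order on the arc. So, for small $c>0$, the weight $\omega(\xi)=m(Q-2\re h)(z)$ satisfies
\begin{equation}\label{omega}
|\omega(\xi)-2x^2|\le Cm^{-1/2}|\xi|x^2\le x^2/10.
\end{equation}
With the notation $\gamma^*(w)=\overline{\gamma(\bar w)}$, define $X(\xi)$ by
\[
\bar z=\gamma^*(-w)+2m^{-1/2}(\gamma^*)'(-w)X(\xi).
\]
Then $X=x+\Ordo(m^{-1/2}x^2)$. The {\em transplant} of a $q$-analytic function $p$ is $G(\xi)=m^{-1/2}\gamma'(w)\e^{-mh(z)}p(z)$. It satisfies $|G|^2\e^{-\omega}\mathrm dA(\xi)=|p|^2\e^{-mQ}\mathrm dA(z)$.

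Expanding $p$ in powers of $\bar z-\gamma^*(-w)$, we see that the transplants are exactly the sums $G=\sum_{r<q}X^rg_r$ with $g_r$ holomorphic. The $r$-th coefficient in this expansion of $p$ is
\[
\sum_{j=r}^{q-1}\frac{(\gamma^*(-w)-\bar z)^{j-r}}{r!(j-r)!}\,\bar\partial^jp(z).
\]
If $p\in\Pol$ and $\|p\|\le1$, then \eqref{local} and Lemma \ref{growth} give, respectively,
\begin{equation}\label{gr}
|g_r|\le C(1+|x|)^{q-1}\e^{\omega/2},\qquad\text{and}\qquad |g_r|\le m^N\ \text{ for }x\ge0.
\end{equation}

\noindent{\bf Smoothed model kernels.}
Let $\ell(G)=c_1G(\eta_1)+c_2G(\eta_2)$. All estimates below are uniform for bounded $c_j,\eta_j$. With $b_r$ as in \eqref{barg}, put $f_r(t)=\overline{\ell(b_r(\cdot,t))}$ and $W=\sum_{r<q}|f_r|^2$. For a function $0\le\theta\le1$ on $\R$, put
\[
k_\theta(\xi)=\sum_{r<q}\int_\R\theta(t)f_r(t)b_r(\xi,t)\dd t=\sum_{r<q}x^r\lambda_{r,\theta}(\xi).
\]
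Here $\lambda_{r,\theta}(\xi)=\int\theta(t)\alpha_r(t)\e^{t\xi}\dd t$, where $\alpha_r$ and each of its derivatives are $\Ordo(\e^{-2t^2/5})$.

By \eqref{barg}, $k_1$ represents $\ell$ on the subspace $\e^{\xi^2/2}A^2_q$ of $L^2(\e^{-2x^2}\mathrm dA)$. In that space, $\|k_\theta\|^2=\int\theta^2W$ and $\ell(k_\theta)=\int\theta W$. The squared norm of $\ell$ on $\e^{\xi^2/2}\mathcal H_{\{x\le0\},q}$ is $\Lambda=\int_{-\infty}^0W$.

Let $\theta_+$ be smooth, equal to $1$ for $t\le\delta$ and to $0$ for $t\ge2\delta$, with $\theta_+^{(j)}=\Ordo(\delta^{-j})$. Put $\theta_-(t)=\theta_+(t+3\delta)$ and $k_\pm=k_{\theta_\pm}$. For $\theta=\theta_\pm$ and $\theta=1-\theta_+$, integration by parts gives, for every $N$,
\begin{equation}\label{lambda}
|\lambda_{r,\theta}(\xi)|\le\frac{C_N}{(1+|\xi|)(1+\delta|\xi|)^N}\ \sup_{t\in\operatorname{supp}\theta}\e^{tx-t^2/3}.
\end{equation}
The supremum is at most $\e^{3x^2/4}$. Consequently, for either choice of sign in the exponent,
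\begin{equation}\label{norms}
\ell(k)=\Lambda+\Ordo(\delta),\qquad
\int_{\D(0,2L)}|k|^2\e^{-2x^2\pm(\omega-2x^2)}\dd A\le\Lambda+\Ordo(\delta)
\end{equation}
for $k=k_+$ and $k=k_-$. Indeed, $W$ is bounded, and by \eqref{omega} and \eqref{lambda} the change of weight costs at most
\[
Cm^{-1/2}\int_{\D(0,2L)}\frac{\e^{-x^2/5}}{1+|\xi|}\dd A=\Ordo(m^{-1/2}\log m).
\]

\begin{lem}\label{functional}
On the transplants of $\Pol$, with the norm of $\Pol$, the functional $\ell$ has squared norm $\Lambda+\Ordo(\delta)$.
\end{lem}

\begin{proof}
{\em Upper bound.} Let $G=\sum X^rg_r$ be the transplant of $p$, where $\|p\|\le1$. The function $G^\flat=\sum x^rg_r$ is $q$-analytic in $\xi$, and \eqref{gr} gives
\begin{equation}\label{flatG}
|G^\flat|+m^{1/2}|G-G^\flat|\le C(1+|x|)^{2q}\e^{21x^2/20}.
\end{equation}
Let $\Pi=\{|x|\le L/2,\ |y|\le L\}$. Up to a negligible error,
\begin{equation}\label{repro}
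\ell(G^\flat)=\int_\Pi G^\flat\,\bar k_1\,\e^{-2x^2}\dd A.
\end{equation}
To see this, note that for evaluation at a single point $\eta$, the integrand has the form $\tilde G(\xi)L^1_{q-1}(|\xi-\eta|^2)\e^{-|\xi-\eta|^2}$, where $\tilde G$ is $q$-analytic and $\tilde G(\eta)=G^\flat(\eta)$. The circular means of $\tilde G$ about $\eta$ form a polynomial of degree less than $q$ in the squared radius, with bounded coefficients. Since $\int_0^\infty t^jL^1_{q-1}(t)\e^{-t}\dd t$ is $1$ for $j=0$ and $0$ for $0<j<q$, the disk $\D(\eta,L/4)$ contributes $G^\flat(\eta)$ up to a negligible error. The rest of $\Pi$ is negligible by \eqref{flatG}.

Next, replacing $k_1$ by $k_+$ in \eqref{repro} causes a negligible error. For fixed $x$, the difference consists of terms
\[
x^{r+s}\e^{-2x^2}\int_{x-\ii L}^{x+\ii L}g_r(\zeta)\,\lambda^*_{s,1-\theta_+}(2x-\zeta)\,\frac{\mathrm d\zeta}{\pi\ii}.
\]
We deform the segment to the right half of the circle $|\zeta-x|=L$. There $|g_r|\le m^N\e^{21x^2/20}$ by \eqref{gr}. Also $|2x-\zeta|\ge L/2$ and $\re(2x-\zeta)\le x$. Since $1-\theta_+$ is supported in $t>0$ and $\delta L=cm^\varepsilon$, \eqref{lambda} bounds the second factor by a negligible multiple of $\e^{3x^2/4}$. Integration in $x$ proves the claim.

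Finally, by \eqref{lambda} and \eqref{flatG}, replacing $G^\flat$ by $G$ costs $\Ordo(m^{-1/2}\log m)$. Thus
\[
\ell(G)=\int_\Pi G\,\bar k_+\,\e^{-2x^2}\dd A+\Ordo(\delta).
\]
The Cauchy--Schwarz inequality and \eqref{norms} give $|\ell(G)|^2\le\Lambda+\Ordo(\delta)$.

{\em Lower bound.} Put $G^\sharp=\sum X^r\lambda_{r,\theta_-}$. By \eqref{lambda} and \eqref{norms},
\[
\ell(G^\sharp)=\Lambda+\Ordo(\delta),\qquad \int_{\D(0,2L)}|G^\sharp|^2\e^{-\omega}\dd A\le\Lambda+\Ordo(\delta).
\]
The function $G^\sharp$ is the transplant of $\sum\bar z^rp_r(z)$, with $p_r$ holomorphic near $z_0$. On $L\le|\xi|\le2L$, the quantities $|p_r|^2\e^{-m\widehat Q}$ are negligible by \eqref{lambda}. For $x\ge0$ we use here that $\widehat Q=2\re h$ and that $\theta_-$ is supported in $t<0$. For $x<0$ we use that $\widehat Q=Q$ and $\omega\ge\frac32x^2$.

Apply Lemma \ref{approx}, rewritten in the variable $z$, to each $\chi_L(\xi)p_r(z)$. The polynomial weights cost only a fixed power of $m$. We obtain $p\in\Pol$ which differs from $\chi_L\sum\bar z^rp_r$ by a function of negligible norm. By \eqref{local}, the transplant $G$ of $p$ has $\ell(G)=\Lambda+\Ordo(\delta)$. Therefore
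\[
\|\ell\|^2\ge2\re\ell(G)-\|p\|^2\ge\Lambda-\Ordo(\delta).\qedhere
\]
\end{proof}

\begin{thm}\label{rate}
Let $z_m=z_0$ be a regular boundary point near which $Q$ is real-analytic, with $\Delta Q(z_0)>0$. For every $\varepsilon>0$, the error in \eqref{edge} is $\Ordo(m^{-1/2+\varepsilon})$, and
\[
\hat B_m(\xi)=\frac{\e^{-|\xi|^2}}{\pi q}\bigg|\sum_{r=0}^{q-1}\frac1{r!}\int_{-\infty}^{-\xi}H_r(t+\xi)H_r(t-\bar\xi)\,\e^{-t^2/2}\dd t\bigg|^2+\Ordo(m^{-1/2+\varepsilon}).
\]
Both estimates are uniform on compact sets.
\end{thm}

\begin{proof}
By Lemma \ref{functional} and polarization in $c_1,c_2$, the kernel of the transplanted space is $\e^{(\xi^2+\bar\eta^2)/2}K_{\{x\le0\},q}(\xi,\eta)+\Ordo(\delta)$. On compact sets, the present coordinate differs from $(z-z_0)/\rho$ by $\Ordo(m^{-1/2})$. Comparing \eqref{omega} with $\varphi_m=|\xi|^2+\Ordo(m^{-1/2})$, we see that the holomorphic function $h_m-mh-\xi^2/2$ is an imaginary constant plus $\Ordo(m^{-1/2})$. This gives the estimate for $\hat K_m$. The formula for $\hat B_m$ follows, since $K_{\{x\le0\},q}(0,0)=q/2$.
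\end{proof}

For $Q=|z|^2$ this is \cite[Theorem 5.10]{HH}. The factor $\e^{-|\xi|^2}$ is omitted from the statement in the 2011 preprint, but it results from the calculation there.

\section{Berezin measure asymptotics for an exterior point}

\noindent{\bf The setting.}
In this section we assume that $\{Q=\widehat Q\}$ is the closure of a connected open set $\Omega$ on which $Q$ is $C^2$ with $\Delta Q>0$. Then $S=\overline\Omega$. Fix $z\in\C$, and write $B=B_m^{\langle z\rangle}$.

\begin{lem}\label{cauchy}
The function $a\mapsto\int\frac{w-z}{w-a}\dd B(w)$ tends to $0$ in $L^1_{\rm loc}(\Omega)$.
\end{lem}

\begin{proof}
Let $E\subset\Omega$ be compact. For large $m$ and all $a\in E$, there are holomorphic polynomials $P_a$ of degree less than $n$ with
\[
P_a(a)=1,\qquad \int|P_a(w)|^2(1+m|w-a|^2)^q\e^{-mQ(w)}\dd A(w)\le Cm^{-1}\e^{-mQ(a)}.
\]
Indeed, by compactness it suffices to check this along convergent sequences of centers $a=z_m\in E$. Then $\Sigma=\C$, and we apply Lemma \ref{approx} to $f=\chi_R$, with $R$ so large that $|v(0)|\le\frac12$.

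Let $p=K_{m,n,q}(\cdot,z)/K_{m,n,q}(z,z)^{1/2}$, so that $\mathrm dB=|p|^2\e^{-mQ}\mathrm dA$. Put $s=m^{-1/2}$, $\beta_r(a)=B(\D(a,r))$, and
\[
g_a(w)=P_a(w)\sum_{r<q}\frac{\bar\partial^rp(a)}{r!}(\bar w-\bar a)^r.
\]
By \eqref{local}, $\|g_a\|^2\le C\beta_s(a)$. All components of $p-g_a$ vanish at $a$. So for $a\ne z$, the function $\frac{w-z}{w-a}(p-g_a)$ belongs to $\Pol$ and vanishes at $z$. It is thus orthogonal to $p$, which means that
\[
\int\frac{w-z}{w-a}\dd B(w)=\int\frac{w-z}{w-a}\,g_a\,\bar p\,\e^{-mQ}\dd A.
\]
Split the last integral at $|w-a|=s$ and at $|w-a|=t:=m^{-1/4}$. We use \eqref{local} on the inner disk, and the Cauchy--Schwarz inequality on the other two parts. This gives the bound
\[
C\Big(s^{-1}\beta_{2s}(a)+s^{-1}\sqrt{\beta_s(a)\beta_t(a)}+t^{-1}\sqrt{\beta_s(a)}\Big).
\]
Since $\int\beta_r\dd A=r^2$, its integral over $E$ is at most $C(s+t+s/t)\to0$.
\end{proof}

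\begin{thm}\label{exterior}
Let $q\ge1$. Under the assumptions of this section, $B_m^{\langle z\rangle}$ converges against bounded continuous functions. For $z\in S$ the limit is the unit point mass at $z$. For $z\notin S$ it is harmonic measure at $z$ for the component of $(\C\cup\{\infty\})\setminus S$ which contains $z$.
\end{thm}

\begin{proof}
Apply Lemma \ref{growth} at a point of $\Omega$. It shows that the density of $B$ is at most
\[
K_{m,n,q}(w,w)\e^{-mQ(w)}\le Cm^N(1+|w|)^N\e^{-mu(w)}.
\]
Outside any neighborhood of $S$, we have $u\ge c\log(2+|w|)$ with $c>0$. So the measures are tight, and every limit $\mu$ is a probability measure on $S$.

By Lemma \ref{cauchy}, $\int(w-a)^{-1}\dd\mu(w)=(z-a)^{-1}$ for almost all $a\in\Omega$. As $\Omega$ is connected, there is a constant $c_1$ with
\begin{equation}\label{pot}
\int\log|w-a|\dd\mu(w)=\log|z-a|+c_1,\qquad a\in\Omega.
\end{equation}
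Both sides are subharmonic in $a$, and a connected open set is non-thin at each point of its closure \cite[Theorem 3.8.3]{Ran}. Hence \eqref{pot} holds on all of $S$.

If $z\notin S$, harmonic measure also satisfies \eqref{pot} on the continuum $S$, with some constant \cite[Section II.4]{ST}. Both measures have finite energy. Their difference has mass zero and constant potential on $S$, hence energy zero, so they coincide.

If $z\in S$, then for each small $r$ there is an $a\in S$ with $|a-z|=r$. By \eqref{pot},
\[
\int\log\big||w-z|-r\big|\dd\mu(w)\le\log r+c_1.
\]
Averaging over $0<r<\epsilon$ gives $\int\log^+(|w-z|/\epsilon)\dd\mu(w)\le C$. Letting $\epsilon\to0$, we conclude that $\mu$ is the point mass at $z$.
\end{proof}

\end{document}
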